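\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Supp}{{\rm Supp}}
\newcommand{\Kss}{{\rm Kss}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\fM}{\mathbf{M}}

\title{K-moduli with positive currents and measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend K-moduli theory to singular Fano varieties whose boundary is an arbitrary closed positive current proportional to the first Chern class. We prove that K-stability is open, that K-stable limits are unique, and that K-semistable limits always exist. When the boundary is a measure on a linear system, we construct a compact Hausdorff moduli space of K-polystable objects, in which log Fano pairs with finitely many real coefficients are dense. The main tool is a Carath\'eodory type theorem, which replaces a K-semistable measure by a finitely supported one with no loss of K-semistability.
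\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

All varieties are defined over $\bC$.

\section{Introduction}

K-polystable log Fano pairs with fixed dimension, volume and rational coefficients form a proper moduli space (see \cite{BX19, ABHLX20, BLX22, LXZ22} and the book \cite{Xu25}). Liu and Zhou \cite{LZ24} extended this to a fixed finite set of real coefficients. There are also versions for linear systems \cite{Lin26} and quasimaps \cite{HM26}. In all of these theories the boundary moves in a finite dimensional family.

In K\"ahler geometry there is no such restriction. A K\"ahler form $\eta\in c_1(X)$ with ${\rm Ric}(\eta)\geq(1-c)\eta$ has the boundary $\theta={\rm Ric}(\eta)-(1-c)\eta$, which is a closed positive current. Currents also appear as limits of $\bR$-divisors whose number of components is unbounded. We show that the main results of K-moduli theory hold for all such boundaries.

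A \emph{twisted Fano pair} $(X,\theta)$ of \emph{mass} $c\in[0,1)$ consists of a klt Fano variety $X$ and a closed positive $(1,1)$-current $\theta\in c\cdot c_1(X)$ with local potentials. For a prime divisor $E$ over $X$, put
$$\beta_\theta(E):=A_X(E)-\ord_E(\theta)-(1-c)S_X(E),$$
where $\ord_E(\theta)$ is the generic Lelong number. The pair is \emph{K-semistable} if $\beta_\theta\geq0$, and \emph{K-stable} if $\beta_\theta\geq\gamma S_X$ for some $\gamma>0$. For an $\bR$-divisor $\theta$, these conditions say $\delta(X,\theta)\geq1$ and $\delta(X,\theta)>1$. See \cite{BBJ21} for their relation to twisted K\"ahler--Einstein metrics.

Fix the dimension $n$, the volume $(-K_X)^n$, and a bound $c_0<1$ on the mass. The varieties underlying K-semistable pairs are then embedded by one system $|-mK_X|$. They lie in a subvariety $Z$ of a Hilbert scheme, on which a projective linear group $G$ acts (Section \ref{subsec: Z}). Let $\mT$ be the space of twisted Fano pairs of mass at most $c_0$ with $X\in Z$. We use the Euclidean topology on $Z$ and the weak topology on currents.

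\begin{theorem}\label{main: currents}{\rm (Theorems \ref{thm: open}, \ref{thm: sep}, \ref{thm: proper})}
The following statements hold.
\begin{enumerate}
\item The K-stable pairs form an open subset of $\mT$.
\item Suppose $p_i\to p$ and $g_ip_i\to p'$ in $\mT$, where $g_i\in G$. If $p$ is K-stable and $p'$ is K-semistable, then $p'\in Gp$. In particular, K-stable pairs have a Hausdorff moduli space.
\item For any sequence of K-semistable $p_i\in\mT$, there are $g_i\in G$ such that a subsequence of $g_ip_i$ converges to a K-semistable pair.
\end{enumerate}
\end{theorem}

For smooth Fano manifolds, the analytic counterpart of (3) is the partial $C^0$ estimate \cite{DS14, DaSz16, LS22}. Here the varieties need not be smoothable, and no regularity of $\theta$ is assumed. Even for $\bR$-divisors, (3) goes beyond the results quoted above, as it imposes no condition on the coefficients, the degrees or the number of components.

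To describe the strictly K-semistable limits we bound the degree, but not the number, of the components. A finite Borel measure $\mu$ on $|-mK_X|$ defines the current $\theta_\mu:=\frac1m\int[D]\,{\rm d}\mu(D)$, whose mass is the total mass $|\mu|$. Let $\mP^{\Kss}$ be the space of K-semistable $(X,\mu)$ with $X\in Z$ and $|\mu|\leq c_0$.

\begin{theorem}\label{main: moduli}{\rm (Theorems \ref{thm: kps}, \ref{thm: moduli})}
Every $(X,\mu)\in\mP^{\Kss}$ has a K-polystable special degeneration, unique up to isomorphism. The K-polystable objects form a compact metrizable quotient $\fM$ of $\mP^{\Kss}$. The classes of log Fano pairs with finitely many real coefficients are dense in $\fM$.
\end{theorem}

Thus the K-moduli spaces of pairs $(X,\frac1m\sum_{j=1}^lt_jD_j)$ with $D_j\in|-mK_X|$, for all $l$ and all real weights of sum at most $c_0$, map to a single compact moduli space. Both theorems rest on the following result.

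\begin{theorem}\label{main: finite}{\rm (Theorem \ref{thm: finite})}
Let $(X,\mu)$ be K-semistable, and let $\Sigma\subset|-mK_X|$ have full measure. Then there are $l\leq h^0(-mK_X)$ divisors $D_j\in\Sigma$ and real numbers $t_j>0$ with $\sum t_j=|\mu|$ such that $(X,\frac1m\sum t_jD_j)$ is K-semistable.
\end{theorem}

Ordinary approximation gives only $\delta\geq1-\epsilon$, which is too weak to compare two limits. Theorem \ref{main: finite} has no error term, and applying it to the product of the two limits reduces separatedness to \cite{LZ24}. For properness we use the method of Kempf and Ness \cite{KN79}, applied to the CM line bundle over a compact subset of $Z$.

We note three limitations. We treat only boundaries proportional to $-K_X$. We construct $\fM$ only as a topological space. Finally, we do not claim Theorem \ref{main: moduli} for arbitrary currents, which need not have limits under one parameter subgroups \cite{Kis91}.

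\section{Preliminaries}

\subsection{Invariants and linear boundaries}

Let $X$ be a klt Fano variety of dimension $n$. We write $A$, $S$, $T$ for the log discrepancy, the expected vanishing order and the pseudo-effective threshold of a prime divisor over $X$, the last two with respect to $-K_X$. By \cite{BJ20}, we have $T\leq(n+1)S$. Moreover $S_\ell\to S$ pointwise, and for each $\epsilon>0$ we have $S_\ell\leq(1+\epsilon)S$ on all divisors once $\ell$ is large and divisible. Here $S_\ell(E)$ is the maximum of $\ord_E$ on $\ell$-basis type divisors. One basis type divisor can attain this maximum for any two given prime divisors \cite[Lemma 3.1]{AZ22}.

A \emph{linear boundary} is a finite formal combination $\mW=\sum a_j[W_j]$, where $a_j\in\bR_{\geq0}$ and $0\neq W_j\subset H^0(-k_jK_X)$ with $k_jK_X$ Cartier. Its mass $c=\sum a_jk_j$ is required to be less than $1$. We put $\ord_E(\mW):=\sum a_j\min_{s\in W_j}\ord_E(s)$, and define $\beta_\mW$ and K-semistability as in the introduction.

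If $D_1,\dots,D_l$ are members of $W\subset H^0(-kK_X)$ in linearly general position, then a proper subspace contains fewer than $\dim W$ of them. Hence
\begin{equation}\label{eq: sample}
\ord_E(W)\leq\frac1l\sum_j\ord_E(D_j)\leq\ord_E(W)+\frac{k\dim W}{l}\,T(E).
\end{equation}

We use the following facts on log Fano pairs $(X,\Delta)$ with real coefficients. For rational coefficients see \cite{Xu25}.
\begin{enumerate}
\item[(F1)] If $\delta(X,\Delta)=1$, then some prime divisor with $\beta=0$ induces a special test configuration with K-semistable central fiber \cite[Theorem 1.2]{LZ24}.
\item[(F2)] If a non-trivial special test configuration of a K-semistable pair has K-semistable central fiber, then its divisor has $\beta=0$ \cite[Proposition 2.13, Corollary 2.14]{LZ24}.
\item[(F3)] A product of two pairs with boundaries proportional to the anticanonical classes is K-semistable if and only if both factors are. This follows from the product theorem \cite{Zhu20} and the continuity of $\delta$ \cite[Proposition 2.10]{LZ24}.
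\end{enumerate}

\subsection{Parameter spaces}\label{subsec: Z}

Fix an \emph{irrational} number $c_1\in(c_0,1)$. The klt Fano varieties of the given dimension and volume with $\delta(X)\geq1-c_1$ are bounded \cite{Jia20}. They include every $X$ that underlies a K-semistable pair of mass at most $c_1$. Since $\min\{\delta(X),1\}$ is rational \cite{LXZ22}, they all satisfy
\begin{equation}\label{eq: strict}
\delta(X)>1-c_1.
\end{equation}
Choose a sufficiently divisible $m$ such that $L:=-mK_X$ is very ample on all of them. There are finitely many Hilbert polynomials, and we treat one at a time.

The embeddings $X\subset\bP^M$ by $|L|$ form a reduced locally closed subscheme $Z$ of the Hilbert scheme, with a $\bQ$-Gorenstein universal family (see \cite{BLX22, Xu25}). Put $G:={\rm PGL}_{M+1}$, and let $\Pi$ be the space of hyperplanes in $\bP^M$. We denote by $\mV_k$ the $G$-equivariant vector bundle on $Z$ with fibers $H^0(X,kL)$. Let $\mP$ be the space of all $(X,\mu)$ with $X\in Z$ and $\mu$ a measure on $\Pi$ of mass at most $c_1$. Both $\mP$ and $\mT$ are metrizable.

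For $t\in\bR_{>0}^l$ with $c:=\sum t_j\leq c_1$, let $U_t\subset Z\times\Pi^l$ be the locus where $(X,\frac1m\sum t_jH_j|_X)$ is K-semistable.

\begin{proposition}\label{prop: U}
The set $U_t$ is Zariski open, and it has a good quotient $U_t\to M_t$ by $G$, where $M_t$ is a proper algebraic space.
\end{proposition}

\begin{proof}
Openness is \cite[Theorem 5.4]{LZ24}. By \cite[Theorem A]{AHLH23}, it remains to check $\Theta$-reductivity, $S$-completeness and the existence part of the valuative criterion. The required extensions of families of pairs are given by \cite[Theorems 6.2, 7.9, 8.2]{LZ24}, or by \cite{Xu25} if $t$ is rational.

In each case the added locus has codimension two or is one integral fiber. So the relative linear equivalences $D_j\sim-mK$ persist, and $K+\Delta\sim_\bR(1-c)K$ shows that $K$ is $\bQ$-Cartier. The new fiber has $\delta\geq1-c_1$. Thus the extended family again defines a map to $[U_t/G]$.
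\end{proof}

\begin{lemma}\label{lem: K}
There is a compact set $K\subset Z$ whose interior meets every $G$-orbit.
\end{lemma}

\begin{proof}
By \eqref{eq: strict} and \eqref{eq: sample}, each $X\in Z$ is in the image of some $U_t$. These images are Zariski open, so finitely many cover $Z$. The projections $U_t\to Z$ are open in the Euclidean topology, so it suffices to find such a compact set in each $U_t$.

Let $u\in U_t$ have closed orbit, and let $O$ be a relatively compact open neighborhood of $u$. Then $GO$ contains the fiber of $U_t\to M_t$ through $u$. A good quotient sends invariant Euclidean closed sets to closed sets \cite{Nee85}. Hence $GO$ contains all nearby fibers, and we conclude by the compactness of $M_t(\bC)$.
\end{proof}

\subsection{Potentials in families}

We write metrics additively, so that $\log|s|$ is a plurisubharmonic (psh) metric with curvature $[{\rm div}(s)]$. Let $\varphi$ be the Fubini--Study metric on $L$, chosen continuously in $X\in Z$, and put $\omega=dd^c\varphi$. A twisted pair of mass $c$ has the form $\theta=\frac cm dd^c\psi$ for a psh metric $\psi$ on $L$. We call $\psi$ \emph{normalized} if $\sup_X(\psi-\varphi)=0$. Note that $\ord_E(\psi)\leq mT(E)$.

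The map $(X,\mu)\mapsto(X,\theta_\mu)$ is continuous and equivariant. By the linearity of pull-back and of restriction of currents to $E$, we have $\ord_E(\theta_\mu)=\frac1m\int\ord_E(H)\,{\rm d}\mu$.

The next lemma is a Hartogs lemma in families; compare \cite{DGG23, PT25}. Near a smooth point of $X$, the nearby members of $Z$ are graphs over a fixed ball. This gives meaning to $L^1_{\rm loc}$ convergence on $X_{\rm reg}$.

\begin{lemma}\label{lem: hartogs}
Let $X_i\to X$ in $Z$, and let $\psi_i=\varphi+u_i$ be normalized psh metrics. After passing to a subsequence, there is a normalized psh metric $\psi=\varphi+u$ on $X$ such that $u_i\to u$ in $L^1_{\rm loc}(X_{\rm reg})$ and $dd^c\psi_i\to dd^c\psi$ weakly. Moreover,
\begin{equation}\label{eq: hartogs}
\limsup u_i(x_i)\leq u(x)\quad\text{whenever } X_i\ni x_i\to x.
\end{equation}
\end{lemma}

\begin{proof}
Since $X_{\rm reg}$ is connected, a subsequence converges there, either in $L^1_{\rm loc}$ or locally uniformly to $-\infty$. The limit $u$ extends to $X$ by normality. At smooth points, \eqref{eq: hartogs} is the usual Hartogs lemma.

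Let $x$ be singular. A general linear space $\Lambda\ni x$ of codimension $n-1$ meets $X_{\rm sing}$ only at $x$. Choose linear spaces $\Lambda_i\to\Lambda$ through $x_i$, a small ball $B$ centered at $x$, and a local potential $\rho$ of $\omega$. The maximum principle on the positive dimensional set $\Lambda_i\cap X_i$ gives
$$u_i(x_i)\leq\max_{\partial B\cap\Lambda_i\cap X_i}u_i+{\rm osc}_B\,\rho .$$
The sets $\partial B\cap\Lambda_i\cap X_i$ accumulate only in $X_{\rm reg}$. Thus $\limsup u_i(x_i)\leq\sup_{\overline B\cap X}u+{\rm osc}_B\,\rho$, and shrinking $B$ proves \eqref{eq: hartogs}. In particular $\sup u=0$.

The currents converge away from $X_{\rm sing}$. They converge everywhere, because they have bounded mass and a closed positive current of bidimension $(n-1,n-1)$ does not charge $X_{\rm sing}$.
\end{proof}

\subsection{Approximation by linear systems}

We need a form of Demailly's approximation \cite{Dem92} which is uniform in $X$. Up to a constant, $\omega^n=e^{2J-2(n+1)\varphi}$, where $J=\frac12\log\sum_I|w_I|^2$ and $w_I\in H^0(K_X+(n+1)L)$ are the Jacobians of the $(n+1)$-tuples of coordinates. In particular,
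$$\ord_E(J)\leq m(n+1)T(E).$$
Also $\omega^n\leq Ce^{-2\varphi/m}$, uniformly on compact subsets of $Z$.

If $\Psi$ is a psh metric on $NL-K_X$ and $s\in H^0(X,NL)$, then $|s|^2e^{-2\Psi}$ is a measure on $X_{\rm reg}$. Let $W(\Psi)$ be the Hilbert space of those $s$ for which it has finite mass.

\begin{lemma}\label{lem: bergman}
Suppose $dd^c\Psi\geq(n+1)\omega$, and let $s_1,\dots,s_d$ be an orthonormal basis of $W(\Psi)$. Then
\begin{equation}\label{eq: OT}
\tfrac12\log\textstyle\sum|s_j|^2\geq\Psi-(n+1)\varphi+J-C_n,
\end{equation}
where $C_n$ depends only on $n$. Moreover,
\begin{equation}\label{eq: ord}
\ord_E(\Psi)-A(E)\leq\ord_E(W(\Psi))\leq\ord_E(\Psi)+m(n+1)T(E).
\end{equation}
\end{lemma}

\begin{proof}
Given $x\in X_{\rm reg}$, choose unitary coordinates such that $x=[1:0:\dots:0]$ and the tangent space is $\{z_{n+1}=\dots=z_M=0\}$. Remove from $X$ a hypersurface which avoids $x$ and contains $X_{\rm sing}$ and all other zeros of $(z_1,\dots,z_n)$.

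On the remaining Stein manifold, apply the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{Dem00} to the section $(z_1,\dots,z_n)$ of $L^{\oplus n}$. Its curvature hypothesis is $dd^c\Psi\geq(n+1)\omega$. If $\Psi(x)>-\infty$, we get $s$ of norm one with $|s|^2e^{-2\Psi}\geq C^{-1}\omega^n$ at $x$, where $C=C(n)$. This section extends to $X$ by square integrability and normality.

This proves \eqref{eq: OT}, and hence the upper bound in \eqref{eq: ord}. The lower bound follows from integrability at a general point of $E$.
\end{proof}

\begin{lemma}\label{lem: limit}
Let $X_i\to X$ in $Z$. Let $\Psi_i$ be a metric on $NL-K_{X_i}$ with $dd^c\Psi_i\geq(n+1)\omega$. Assume $\Psi_i$ is a positive combination, with fixed coefficients, of normalized psh metrics converging as in Lemma \ref{lem: hartogs}, and let $\Psi$ be the limit.

After passing to a subsequence, any chosen orthonormal bases of $W(\Psi_i)$ converge in $\mV_N$. Their limits span a subspace $W\neq0$ with
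$$\ord_E(W)\leq\ord_E(\Psi)+m(n+1)T(E).$$
The unitarily invariant probability measures on the linear systems $|W(\Psi_i)|$ converge to a measure on $|W|$ which charges no proper subspace.
\end{lemma}

\begin{proof}
We have $\Psi_i\leq(N+\frac1m)\varphi$ and $\omega^n\leq Ce^{-2\varphi/m}$, so the bases $s_{i,j}$ are bounded in $\mV_N$. We may assume $s_{i,j}\to s_j$. Inequality \eqref{eq: OT} passes to the limit, which gives $W\neq0$ and the bound. For a standard complex Gaussian vector $(\xi_j)$, the sections $\sum\xi_js_{i,j}$ converge to $\sum\xi_js_j$. This limit almost surely avoids any given proper subspace of $W$.
\end{proof}

\section{Reduction to finitely many components}

The key point is that a linear system can be split into two smaller ones. We use the summation formula for multiplier ideals, which was applied to K-stability in \cite{XZ21}.

\begin{lemma}\label{lem: split}
Let $W',W''\subset H^0(-kK_X)$ be non-zero subspaces. If $\mW+a[W'+W'']$ is K-semistable, then so is
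$$\mW_t:=\mW+t[W']+(a-t)[W'']$$
for some $t\in[0,a]$.
\end{lemma}

\begin{proof}
For each $E$, the set $I_E:=\{t\in[0,a]\mid\beta_{\mW_t}(E)\geq0\}$ is a closed interval, possibly empty. By Helly's theorem on the line, it suffices to show that $I_{E_1}\cap I_{E_2}\neq\emptyset$ for any $E_1,E_2$.

Let $c$ be the mass, fix $\epsilon\in(0,1)$, and put $\kappa=(1-c)(1-\epsilon)$. Choose a basis type divisor $B\sim_\bQ-K_X$ with $\ord_E(B)\leq(1+\epsilon)S(E)$ for all $E$, and $\ord_{E_j}(B)\geq(1-\epsilon)S(E_j)$ for $j=1,2$. By K-semistability,
$$(X,\ \kappa B+\mW+a[W'+W''])$$
is klt. Its total mass is $c+\kappa<1$.

Let $q$ be the Cartier index of $K_X$, and let $Y$ be the affine cone over $(X,-qK_X)$. Replace each linear system by the ideal it generates on $Y$. The divisor over the vertex has log discrepancy $(1-c-\kappa)/q>0$, so the resulting pair on $Y$ is klt. Let $\mathfrak a',\mathfrak a''$ be the ideals of $W',W''$, and let $\mathfrak b$ be the formal product of the remaining data. The summation formula \cite{Tak06, JM08} gives
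$$\mathcal O_Y=\mathcal J\big(\mathfrak b\cdot(\mathfrak a'+\mathfrak a'')^a\big)=\sum_{t\in[0,a]}\mathcal J\big(\mathfrak b\cdot\mathfrak a'^{\,t}\cdot\mathfrak a''^{\,a-t}\big).$$
Real exponents cause no difficulty, since they can first be increased slightly to rational ones.

One summand is trivial at the vertex. As it is homogeneous, it is trivial everywhere. So $(X,\kappa B+\mW_t)$ is klt for some $t=t(\epsilon)$, and
$$\beta_{\mW_t}(E_j)>\kappa\,\ord_{E_j}(B)-(1-c)S(E_j)\geq-2\epsilon S(E_j).$$
Any limit point of $t(\epsilon)$ as $\epsilon\to0$ lies in $I_{E_1}\cap I_{E_2}$.
\end{proof}

\begin{theorem}\label{thm: finite}
Let $X$ be a klt Fano variety with $mK_X$ Cartier, and let $\mu$ be a K-semistable measure on $|-mK_X|$. Let $\Sigma_1,\dots,\Sigma_r$ be disjoint Borel sets whose union has full measure. Then there is a K-semistable measure $\nu$ concentrated on $\bigcup\Sigma_a$ such that, for every $a$:
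\begin{enumerate}
\item $\nu(\Sigma_a)=\mu(\Sigma_a)$;
\item $\nu|_{\Sigma_a}$ consists of at most $h^0(-mK_X)$ atoms.
\end{enumerate}
\end{theorem}

\begin{proof}
Discard the null sets, and let $W_a$ be the span of $\Sigma_a$. We have $\ord_E(W_a)\leq\ord_E(D)$ for all $D\in\Sigma_a$. Hence $\frac1m\sum\mu(\Sigma_a)[W_a]$ is K-semistable. Choose a basis of each $W_a$ inside $\Sigma_a$, and split off its members one at a time by Lemma \ref{lem: split}.
\end{proof}

The function $\ord_E$ takes finitely many values on $|-mK_X|$. By refining the partition, we can therefore also arrange $\beta_\nu(E)=\beta_\mu(E)$ for any given $E$.

\section{Openness}

\begin{theorem}\label{thm: open}
The K-stable locus is open in $\mT$.
\end{theorem}

\begin{proof}
Let $(X_i,\theta_i)\to(X,\theta)$ with masses $c^{(i)}\to c$, and suppose $\beta_\theta\geq\gamma S$ with $0<\gamma<1$. It suffices to find a subsequence of K-stable pairs. By Lemma \ref{lem: hartogs}, we may assume that normalized potentials $\psi_i$ converge to a potential $\psi$ of $\theta$. Apply Lemma \ref{lem: limit} to
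$$\Psi_i=k\psi_i+(n+1+\tfrac1m)\varphi,\qquad N=k+n+1,$$
and let $W$ be the resulting subspace.

Take $k$ large, a rational number $a$ such that $akm$ is slightly greater than $c$, and many general members $D_1,\dots,D_l$ of $|W|$. By Lemma \ref{lem: limit} and \eqref{eq: sample}, the divisor $\Delta=\frac al\sum D_j$ has mass less than $1$ and satisfies
$$A-\ord(\Delta)\geq(1-c+\gamma/2)S.$$
Each $D_j$ is a limit of members of $|W(\Psi_i)|$, and these define divisors $\Delta_i$ on $X_i$. The stability threshold is lower semicontinuous in families of log Fano $\bQ$-pairs \cite{BL22}. So $A-\ord(\Delta_i)\geq(1-c+\gamma/3)S$ on $X_i$ for $i\gg0$.

By \eqref{eq: ord}, we have $\ord(\Delta_i)\geq\ord(\theta_i)-aA$ for $i\gg0$. Since $\ord(\theta_i)\leq(n+1)S$, we obtain
$$(1+a)\big(A-\ord(\theta_i)\big)\geq\big(1-c+\gamma/3-a(n+1)\big)S.$$
Here $a=O(1/k)$. If $k$ was chosen large enough, then $\beta_{\theta_i}\geq\gamma S/5$ for $i\gg0$.
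\end{proof}

\section{Separatedness and K-polystable degeneration}

\subsection{Common degenerations}

Let $\lambda$ be a one parameter subgroup of $G$. For a point $x$ of $\Pi$ or of the Hilbert scheme, put $x^\pm:=\lim_{t\to0}\lambda(t)^{\pm1}x$. For a measure $\mu$ on $\Pi$, let $\mu^\pm$ be its push-forward under $H\mapsto H^\pm$. By dominated convergence, $\lambda(t)^{\pm1}\mu\to\mu^\pm$. If $\lambda$ is non-trivial and $X^+\in Z$, then $\lambda$ defines a non-trivial special test configuration of $X$. We denote its divisor by $E_\lambda$.

\begin{proposition}\label{prop: S}
Suppose $p_i\to p=(X,\mu)$ and $g_ip_i\to p'=(X',\mu')$ in $\mP$, where $p$ and $p'$ are K-semistable. Then, after moving $p$ and $p'$ in their orbits, there is a one parameter subgroup $\lambda$ such that
$$(X^+,\mu^+)=(X'^-,\mu'^-)$$
is a K-semistable point of $\mP$. If $(g_i)$ is unbounded, we can take $\lambda$ non-trivial with $\beta_\mu(E_\lambda)=0$.
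\end{proposition}

\begin{proof}
Write $p_i=(X_i,\mu_i)$. We pass to subsequences freely. If $(g_i)$ is unbounded, we assume that it leaves every compact set.

\medskip
\textbf{Step 1}. \textit{We choose $\lambda$.}
By the Cartan decomposition and the compactness of the unitary group, we may assume that the $g_i$ are positive elements of the diagonal torus. We may also assume that $\chi(g_i)$ converges in $[0,\infty]$ for each character $\chi$. After multiplying $(g_i)$ by a convergent sequence, we have $\chi(g_i)=1$ for all $i$ whenever the limit lies in $(0,\infty)$.

Let $F$ be a finite set of characters. Call a one parameter subgroup $\lambda$ of the torus \emph{$F$-adapted} if, for $\chi\in F$, the pairing $\langle\chi,\lambda\rangle$ is positive, zero or negative according as $\chi(g_i)$ tends to $0$, $1$ or $\infty$. Such $\lambda$ exist, because $-\log g_i$ satisfies these rational linear conditions for $i\gg0$.

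Let $F_0$ consist of the roots and of the differences of weights in the Pl\"ucker embedding of the Hilbert scheme. The limits $x^\pm$ are the same for all $F_0$-adapted subgroups. Fix one such $\lambda$. It is non-trivial if $(g_i)$ is unbounded.

\medskip
\textbf{Step 2}. \textit{We replace both measures at once by finitely supported ones.}
Let $\pi$ be a weak limit of the measures $({\rm id},g_i)_*\mu_i$ on $\Pi\times\Pi$. Its marginals are $\mu$ and $\mu'$. View $(H,H')$ as the divisor $H\times X'+X\times H'$ in $|-mK_{X\times X'}|$.

We claim that $(X\times X',\pi)$ is K-semistable. For a divisor $E$ over $X\times X'$, the number $\beta_\pi(E)$ depends only on the masses which $\mu$ and $\mu'$ give to the level sets of $\ord_E$. Theorem \ref{thm: finite} gives finitely supported K-semistable measures on $X$ and $X'$ with the same masses. So $\beta_\pi(E)\geq0$ by (F3).

Now fix a finite Borel partition of $\Supp(\pi)$. Theorem \ref{thm: finite} on $X\times X'$ gives a K-semistable measure
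$$\nu=\sum_{j=1}^lt_j\delta_{(H_j,H_j')},\qquad(H_j,H'_j)\in\Supp(\pi),$$
which has the same mass as $\pi$ on each part. By (F3), both $q=(X,H_1,\dots,H_l)$ and $q'=(X',H'_1,\dots,H'_l)$ lie in $U_t$. Each point of $\Supp(\pi)$ is a limit of points of the graphs of $g_i$. As $U_t$ is open, we obtain $q_i\in U_t$ with $q_i\to q$ and $g_iq_i\to q'$.

\medskip
\textbf{Step 3}. \textit{We show that $q^+=q'^-\in U_t$.}
Since $M_t$ is separated, $q$ and $q'$ have the same image in $M_t$. Pull $U_t$ back to an affine \'etale neighborhood of this image. We get an affine $G$-variety to which the two convergent sequences lift. Embed it in a representation, and let $F$ be the set of weights.

If $\chi(g_i)\to\infty$, then the $\chi$-component of $q$ vanishes. If $\chi(g_i)\to0$, then that of $q'$ vanishes. The remaining components of $q$ and $q'$ agree. Thus an $(F\cup F_0)$-adapted subgroup and its inverse take $q$ and $q'$ to the same limit in $U_t$. By Step 1, this limit is $q^+=q'^-$.

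\medskip
\textbf{Step 4}. \textit{We return to the measures.}
Step 3 shows that $X^+=X'^-\in Z$. Since $\lambda$ was fixed before the partition, we may choose the partition in three ways.

First, let the set $\{H^+\neq H'^-\}$ be one part. It contains no atom of $\nu$, so it is $\pi$-null. Hence $\mu^+=\mu'^-$.

Next, let $E$ be a divisor over $X^+$, and partition by the values of $\ord_E(H^+)$. Then $\beta_{\mu^+}(E)$ equals the $\beta$-invariant of $E$ for $q^+\in U_t$, so it is non-negative.

Finally, if $\lambda$ is non-trivial, partition by the values of $\ord_{E_\lambda}(H)$. Then $\beta_\mu(E_\lambda)=0$ by (F2) applied to $q$.
\end{proof}

\subsection{Uniqueness of K-stable limits}

\begin{theorem}\label{thm: sep}
Suppose $p_i\to p=(X,\theta)$ and $g_ip_i\to p'=(X',\theta')$ in $\mT$, where $p$ is K-stable and $p'$ is K-semistable. Then $(g_i)$ is bounded. In particular, $p'\in Gp$.
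\end{theorem}

\begin{proof}
Suppose that $(g_i)$ leaves every compact set. Let $c$ be the common mass of $p$ and $p'$, and let $\psi_i$ be a potential for $p_i$. Put $k_1=(2n+3)(n+1)$ and $N=k+n+1+k_1$, and consider
$$\Psi_i:=k\psi_i+(n+1+\tfrac1m)\varphi+k_1g_i^*\varphi .$$
Its curvature dominates both $(n+1)\omega$ and $(n+1)g_i^*\omega$. Let $\mu_i$ be the unitarily invariant measure of mass $cN/k$ on $|W(\Psi_i)|$. It does not change when a constant is added to $\Psi_i$.

We can therefore normalize the three summands on $X_i$, or on $g_iX_i$, and apply Lemmas \ref{lem: hartogs} and \ref{lem: limit} on each side. We get limits $\mu$ of $\mu_i$ and $\mu'$ of $g_i\mu_i$. They are supported on linear systems $|W|$ and $|W'|$, charge no proper subspaces, and satisfy
\begin{align*}
\ord(W)&\leq k\,\ord(\psi)+m(k_1+n+1)T,\\
\ord(W')&\leq k\,\ord(\psi')+m(2n+3)T,
\end{align*}
where $\psi,\psi'$ are potentials of $\theta,\theta'$. It follows that
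\begin{align*}
\beta_\mu&\geq\beta_\theta-\frac ck(k_1+n+1)T,\\
\beta_{\mu'}&\geq\beta_{\theta'}+\frac ck\big(k_1S-(2n+3)T\big)\geq0 .
\end{align*}
For large $k$, we have $cN/k\leq c_1$ and $\beta_\mu(E)>0$ for every $E$.

Re-embed by $|NL|$, using local frames of $\mV_N$ near $X$ and $X'$. The projective transformations induced by $g_i$ are still unbounded. Indeed, in either embedding, boundedness is equivalent to a bound on the oscillation of $g_i^*\varphi-\varphi$ on $X_i$. Proposition \ref{prop: S}, with $Nm$ in place of $m$, now gives a divisor $E$ with $\beta_\mu(E)=0$. This is a contradiction.
\end{proof}

The orbit relation on the K-stable locus is therefore closed. Since the quotient map is open, the orbit space is Hausdorff.

\subsection{K-polystable degeneration}

\begin{definition}
A point $p=(X,\mu)\in\mP^{\Kss}$ is \emph{K-polystable} if every limit $(X^+,\mu^+)$ which lies in $\mP^{\Kss}$ belongs to $Gp$.
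\end{definition}

The stabilizer of a measure need not be algebraic. We use instead the algebraic group
$$\Gamma(p):=\{g\in G\mid gX=X,\text{ and } gH=H\text{ for all }H\in\Supp(\mu)\}.$$

\begin{lemma}\label{lem: Gamma}
The function $\dim\Gamma$ is upper semicontinuous on $\mP$. If $p^+=(X^+,\mu^+)$ lies in $\mP\setminus Gp$, then $\dim\Gamma(p^+)>\dim\Gamma(p)$.
\end{lemma}

\begin{proof}
If $p_i\to p$, then every point of $\Supp(\mu)$ is a limit of points of $\Supp(\mu_i)$. So any limit of the Lie algebras of $\Gamma(p_i)$ lies in that of $\Gamma(p)$. This proves the first claim.

Let $\Sigma$ be the set of $H\in\Supp(\mu)$ with $H^+\in\Supp(\mu^+)$. It has full measure, so $\Sigma$ and $\Sigma^+$ are dense in the two supports. Consider the stabilizers of the tuples $(X,(H)_{H\in\Sigma})$ and $(X^+,(H^+)_{H\in\Sigma})$, and the set of $g$ taking the first tuple to the second. By noetherianity, these three closed subsets of $G$ do not change if $\Sigma$ is replaced by a suitable finite subset.

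Call the resulting finite tuples $q$ and $q^+$. If $q^+\in Gq$, then $p^+\in Gp$. Otherwise $q^+$ lies in the boundary of $Gq$, and its stabilizer has larger dimension.
\end{proof}

\begin{theorem}\label{thm: kps}
For $p\in\mP^{\Kss}$, the closure of $Gp$ in $\mP^{\Kss}$ contains a unique K-polystable orbit. It is reached from $p$ by a one parameter subgroup. Moreover, $p$ is K-polystable if and only if $Gp$ is closed in $\mP^{\Kss}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem: Gamma}, a point of the closure which maximizes $\dim\Gamma$ is K-polystable. By Proposition \ref{prop: S}, any two points of the closure have a common K-semistable degeneration by one parameter subgroups. Applied to two K-polystable points, this gives uniqueness. Applied to $p$ and a K-polystable point, it gives the second assertion.

A closed orbit is clearly K-polystable. Conversely, let $p$ be K-polystable and let $p'$ be in the closure of $Gp$. Then $p'$ degenerates to a point of $Gp$ by a one parameter subgroup. On the other hand, $\dim\Gamma(p')\geq\dim\Gamma(p)$ by semicontinuity. Lemma \ref{lem: Gamma} gives $p'\in Gp$.
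\end{proof}

\section{Properness}

We fix a compact set $K\subset Z$ as in Lemma \ref{lem: K}, and continuous Hermitian metrics on the bundles $\mV_k$.

\subsection{The Kempf--Ness function}

The leading term of the Knudsen--Mumford expansion gives a $G$-linearized $\bQ$-line bundle
$$\mathcal D:=\lim_{k\to\infty}\frac{\det\mV_k}{km\,{\rm rank}\,\mV_k}$$
on $Z$. It is a negative multiple of the CM line bundle. Fix a continuous metric on it, and put $d(X,g):=\log(\|g\ell\|/\|\ell\|)$ for $0\neq\ell\in\mathcal D_X$. For $p=(X,\frac cm dd^c\psi)$, define
$$\Phi(p,g):=(1-c)\,d(X,g)+\frac cm\Big(\sup_{gX}(g_*\psi-\varphi)-\sup_X(\psi-\varphi)\Big).$$
Then $\Phi(p,hg)=\Phi(p,g)+\Phi(gp,h)$. For a linear boundary $\mW=\sum a_j[W_j]$ of mass $c$ with $W_j\subset H^0(X,k_jL)$, define
$$\Phi_\mW(g):=(1-c)\,d(X,g)+\sum a_j\log\big\|g|_{W_j}\big\|.$$

Let $(C,0)$ be a smooth pointed curve with local parameter $t$. Let $g\colon C\setminus0\to G$ be a morphism such that $g(t)X$ has a limit $X'\in Z$. Then $X'$ defines a divisorial valuation $v$ on $X\times C$. Put $A':=A_{X\times C,\,X\times0}(v)$. Comparing relative canonical bundles at the generic point of $X'$, we see that
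\begin{equation}\label{eq: order}
g(t)s\text{ has order }v(s)-kmA'\text{ at }0\qquad\text{for }s\in H^0(X,kL)\otimes\mathcal O_{C,0}.
\end{equation}
Choose an $\mathcal O_{C,0}$-basis of this module which diagonalizes the lattice given by $\mV_k$. Let $B_k\sim_\bQ-K_{X\times C/C}$ be its basis type divisor, defined near $X\times0$. By \eqref{eq: order}, the limit $S':=\lim v(B_k)$ exists, and
\begin{equation}\label{eq: d}
d(X,g(t))=(A'-S')\log|t|^{-1}+O(1).
\end{equation}
For a special test configuration with $v|_{\bC(X)}=b\cdot\ord_E$, we have $A'=bA(E)$ and $S'=bS(E)$.

The next lemma is a form of CM minimization; compare \cite{BX19}.

\begin{lemma}\label{lem: bounded}
If $\mW$ is K-semistable, then $\Phi_\mW$ is bounded below on $\{g\mid gX\in K\}$.
\end{lemma}

\begin{proof}
Along a curve as above, \eqref{eq: order} and \eqref{eq: d} give
$$\Phi_\mW(g(t))=\big(A'-v(\mW)-(1-c)S'\big)\log|t|^{-1}+O(1).$$
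The restriction of $B_k$ to $X\times0$ is of basis type. By K-semistability and inversion of adjunction,
$$\big(X\times C,\ X\times0+\mW+(1-\epsilon)(1-c)B_k\big)$$
is lc near $X\times0$ for each $\epsilon\in(0,1)$ and $k\gg0$. So the coefficient of $\log|t|^{-1}$ is non-negative.

Choose a smooth compactification $\overline G$ of $G$ with simple normal crossing boundary, such that $g\mapsto gX$ extends to a morphism to the closure of $Z$. Let $G'\subset\overline G$ be the open preimage of $Z$. After further blowups in the boundary, the coordinates of the sections $gs$, for $s\in W_j$, generate an invertible fractional ideal on $G'$.

Locally on $G'$ we then have $\Phi_\mW=\sum e_i\log|z_i|^{-1}+O(1)$, where the $z_i$ define the boundary. Testing on general transversal curves shows that $e_i\geq0$. The preimage of $K$ in $G'$ is compact, so the lemma follows.
\end{proof}

For a current we only find positions where $\Phi$ is nearly minimal at a given scale, as in Ekeland's principle.

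\begin{lemma}\label{lem: stationary}
Let $p=(X,\theta)\in\mT$ be K-semistable, and let $\Omega\subset G$ be compact. Then there is $g\in G$ with $gX\in K$ such that
$$\Phi(gp,h)\geq-1\quad\text{for all }h\in\Omega\text{ with }hgX\in K.$$
\end{lemma}

\begin{proof}
We may assume $X\in K$ and $\psi$ is normalized. If the statement fails, we find products $g_j=h_j\cdots h_1$ with $h_j\in\Omega$, $g_jX\in K$ and $\Phi(p,g_j)<-j$. Put $V=H^0(X,L)$. By the compactness of $K$ and $\Omega$,
$$|d(X,g_j)|+\big|\log\|g_j|_V\|\big|+\sup|g_{j*}\varphi-\varphi|\leq Cj.$$
Constants denoted by $C$ are independent of $j$ and $k$.

Put $\Psi=k\psi+(n+1+\frac1m)\varphi$ and $W_k=W(\Psi)$. The integral $\int|s|^2e^{-2\Psi}$ is unchanged when $s$ and $\Psi$ are both moved by $g_j$. Comparing it with the $L^2$ norm defined by $\varphi$ and $\omega^n$ on $g_jX$, we obtain
$$\log\|g_j|_{W_k}\|\leq k\sup(g_{j*}\psi-\varphi)+Cj+C_k.$$
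The linear boundary
$$\mW:=\frac c{km}[W_k]+\frac{(n+1)^2}{km}[V]$$
has mass $c+O(1/k)$. It is K-semistable by \eqref{eq: ord}, because $V$ is base point free. The estimates above give
$$\Phi_\mW(g_j)\leq\Phi(p,g_j)+\frac{Cj}k+C_k.$$
For a fixed large $k$ this tends to $-\infty$, contradicting Lemma \ref{lem: bounded}.
\end{proof}

\subsection{Destabilization inside $Z$}

\begin{lemma}\label{lem: destab}
If $p=(X,\theta)\in\mT$ is not K-semistable, then there is a one parameter subgroup $\lambda$ with $X^+\in Z$ and $\Phi(p,\lambda(t))\to-\infty$ as $t\to0$.
\end{lemma}

\begin{proof}
\textbf{Step 1}. \textit{We find $\lambda$ with $X^+\in Z$ and $\beta_\theta(E_\lambda)<0$.}
By \eqref{eq: strict} and \eqref{eq: sample}, there is an effective $\bR$-divisor $\Delta'$ of mass $c_1$ with $\beta_{\Delta'}\geq\gamma S$ for some $\gamma>0$. Choose $E_0$ with $\beta_\theta(E_0)<0$. Define $s_0\in(0,1)$ by
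$$(1-s_0)\beta_{\Delta'}(E_0)+\tfrac12s_0\beta_\theta(E_0)=0,$$
and fix $0<\epsilon<(1-s_0)\gamma$. Average many general members of the system $W_k$ above, for large $k$. By \eqref{eq: ord} and \eqref{eq: sample}, we get an effective $\bR$-divisor $\Delta$ with the same mass as $\theta$ such that
$$\beta_\theta\leq\beta_\Delta+\epsilon S,\qquad\beta_\Delta(E_0)\leq\tfrac12\beta_\theta(E_0).$$

Let $s$ be the largest number for which $\Delta_s:=(1-s)\Delta'+s\Delta$ is K-semistable. Since $|\beta_\Delta-\beta_{\Delta'}|\leq CS$, we have $0<s\leq s_0$ and $\delta(X,\Delta_s)=1$. Let $E$ be a divisor given by (F1). Then
$$\beta_\theta(E)\leq-\frac{1-s}s\,\beta_{\Delta'}(E)+\epsilon S(E)<0.$$
The central fiber of the associated test configuration $\mX$ carries a K-semistable boundary of mass at most $c_1$. As in Proposition \ref{prop: U}, $\mX$ is $\bQ$-Gorenstein and its central fiber belongs to $Z$. So $\mX$ is induced by a one parameter subgroup $\lambda$ of $G$.

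\medskip
\textbf{Step 2}. \textit{We estimate $\Phi$ along $\lambda$.}
Write $\ord_{X^+}|_{\bC(X)}=b\cdot\ord_E$. On $\mX\setminus X^+$, consider the function
$$\lambda(t)_*\psi-\varphi-b\big(\ord_E(\psi)-mA(E)\big)\log|t|.$$
It is locally the sum of a psh function and a function continuous on $\mX$. Near a general point of $E=\{z=0\}$ we have $\psi\leq\ord_E(\psi)\log|z|+O(1)$. By the comparison used for \eqref{eq: order}, our function is therefore bounded above near general points of $X^+$. As $\mX$ is normal, the psh summand extends across $X^+$. Hence the function is bounded above on $\{|t|\leq1\}$. Together with \eqref{eq: d}, this gives
$$\Phi(p,\lambda(t))\leq b\,\beta_\theta(E)\log|t|^{-1}+O(1),$$
which tends to $-\infty$.
\end{proof}

\begin{theorem}\label{thm: proper}
Let $p_i\in\mT$ be K-semistable. Then there are $g_i\in G$ such that a subsequence of $g_ip_i$ has a K-semistable limit. The same holds in $\mP^{\Kss}$.
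\end{theorem}

\begin{proof}
Exhaust $G$ by increasing compact sets $\Omega_i$, and move $p_i=(X_i,\theta_i)$ to the position given by Lemma \ref{lem: stationary} for $\Omega_i$. Then $X_i\in K$. By Lemma \ref{lem: hartogs}, we may assume that $X_i$, the masses and the normalized potentials converge. Call the limit $p=(X,\theta)$.

Let $h\in G$ be such that $hX$ is in the interior of $K$. For $i\gg0$ we have $h\in\Omega_i$ and $hX_i\in K$. By \eqref{eq: hartogs},
$$\Phi(p,h)\geq\limsup\Phi(p_i,h)\geq-1.$$
Suppose $p$ is not K-semistable, and take $\lambda$ as in Lemma \ref{lem: destab}. Choose $h_0\in G$ such that $h_0X^+$ is in the interior of $K$. The inequality above applies to $h=h_0\lambda(t)$ for small $t$. But
$$\Phi(p,h_0\lambda(t))=\Phi(p,\lambda(t))+O(1)\to-\infty,$$
a contradiction.

For measures $\mu_i$, apply this to the currents $\theta_{\mu_i}$. Then pass to a subsequence along which the translated measures converge.
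\end{proof}

\subsection{The compact K-moduli space}

Let $\fM$ be the set of K-polystable orbits, and let $\varpi\colon\mP^{\Kss}\to\fM$ be the map given by Theorem \ref{thm: kps}. We give $\fM$ the quotient topology.

\begin{theorem}\label{thm: moduli}
The space $\fM$ is compact and metrizable. For $\sum t_j\leq c_0$, the natural maps $M_t(\bC)\to\fM$ are continuous, and the union of their images is dense.
\end{theorem}

\begin{proof}
We first show that the relation $\varpi(p)=\varpi(p')$ is closed. Let $p_i\to p$ and $p'_i\to p'$ in $\mP^{\Kss}$, where $p_i$ and $p_i'$ have the same K-polystable degeneration $r_i$. By Theorem \ref{thm: proper}, we may assume $r_i\to r\in\mP^{\Kss}$. Since $r_i$ is in the closure of $Gp_i$, suitable translates of $p_i$ converge to $r$. Proposition \ref{prop: S} gives $\varpi(p)=\varpi(r)$. In the same way, $\varpi(p')=\varpi(r)$.

Next, $\varpi$ sends each closed invariant set $F$ to a closed set. Indeed, suppose $p_i\to p$ and $\varpi(p_i)=\varpi(f_i)$ with $f_i\in F$. By Theorem \ref{thm: proper} we may assume $f_i\to f\in F$. Then $\varpi(p)=\varpi(f)$.

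For an open set $O\subset\mP^{\Kss}$, the set
$$O^\sharp:=\fM\setminus\varpi(\mP^{\Kss}\setminus GO)$$
is therefore open. It is contained in $\varpi(O)$, and it contains the class of every K-polystable point of $O$. Letting $O$ run through a countable base, we obtain a countable base of $\fM$. Since the relation is closed, small sets of this form separate distinct points. So $\fM$ is Hausdorff and second countable. It is sequentially compact by Theorem \ref{thm: proper}, hence compact and metrizable.

The map $U_t\to\mP^{\Kss}$ given by $\mu=\sum t_j\delta_{H_j}$ is continuous and equivariant. Its composition with $\varpi$ is constant on orbit closures, so it factors through $M_t(\bC)$. The induced map is continuous because $M_t(\bC)$ has the quotient topology \cite{Nee85}.

Finally, apply Theorem \ref{thm: finite} to partitions of $\Pi$ into sets of small diameter. It shows that every point of $\mP^{\Kss}$ is a limit of K-semistable points with finite support.
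\end{proof}

\end{document}
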